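\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\rk}{rk}
\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bR{\mathbb R}
\def\bC{\mathbb C}\def\bP{\mathbb P}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cO{\mathcal O}
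\def\cP{\mathcal P}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\bfA{\mathbf A}\def\bfE{\mathbf E}\def\bfH{\mathbf H}
\def\ga{\gamma}\def\Ga{\Gamma}\def\si{\sigma}\def\om{\omega}\def\vi{\phi}

\begin{document}
\title{Wall-crossing structures on Poisson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Counting invariants of Bridgeland stability conditions on a surface satisfy the wall-crossing formula in the quantum torus if the global dimension is at most $2$, but not in general.
We show that on a surface with an anticanonical curve the formula holds with no bound on the global dimension, once the quantum torus is replaced by the derived Hall algebra of the curve.
For all split rational surfaces over a finite field with a smooth anticanonical curve, we determine the resulting stability data on the whole connected component containing the geometric stability conditions.
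They are obtained by factorizing finite products of dilogarithms in a derived elliptic Hall algebra.
This gives the number of semistable objects of every class, whether or not their moduli stack is smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A stability condition on a triangulated category, in the sense of Bridgeland \cite{Bri}, equips every object with a Harder--Narasimhan (HN) filtration.
The uniqueness of this filtration is an identity in the Hall algebra, which relates the semistable objects of nearby stability conditions.
The Hall algebra is too large for computations, and one wants to move the identity to a smaller algebra.
For 3CY categories this algebra is the quantum torus, and the outcome is the theory of stability data and wall-crossing structures of Kontsevich and Soibelman \cite{KS1,KS2}.
\medskip

On a surface $X$, the groups $\mathrm{Ext}^2$ between HN factors obstruct the passage to the quantum torus.
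Joyce \cite{Joy} proved a wall-crossing formula for Gieseker stability when $-K_X$ is nef.
Mozgovoy \cite{Moz} showed that the obstruction disappears for stability conditions of global dimension $\le2$, and that the stability conditions $\si_{\beta,\om}$ attached to pairs of divisors have this property when $-K_X$ is nef.
Two problems remain.
The first is to find a wall-crossing formula outside this range.
The second is to compute the stability data.
For $\bP^2$ a large part of them is given by Bousseau's scattering diagram \cite{Bou}.
For del Pezzo surfaces a description by attractor invariants was proposed in \cite{BMP}; see \cite{BDLP} for $\bP^2$ and \cite{Xing} for the toric cases.
These approaches count objects on $X$ only when the obstruction vanishes.
In this paper we will solve both problems for split rational surfaces with a smooth anticanonical curve, and the first one for all surfaces with an anticanonical curve.
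\medskip

Let $X$ be a surface over a finite field $k$ with $q$ elements and let $E\subset X$ be an anticanonical curve.
We count semistable objects together with their derived restrictions to $E$.
For a stability condition $\si=(Z,\cP)$ and a phase $\vi$, this gives a series
$$A_{\si,\vi}=\sum_{F\in\cP_\vi}\frac{(-q^{1/2})^{\chi(F,F)}}{|\Aut F|}\,[F|_E]\,x^{[F]}$$
with coefficients in the derived Hall algebra of $E$.
We will prove in Theorem \ref{th:wc} that these series always satisfy the wall-crossing formula.
The reason is that the obstruction groups between HN factors are preserved by restriction to $E$, so that the product in the Hall algebra of $E$ accounts for them.
When the global dimension is $\le2$, forgetting the restrictions recovers the formula of \cite{Moz}.
\medskip

If $E$ is smooth, this Hall algebra can be described explicitly.
It is assembled from copies of one algebra $\bfH$, a derived version of the elliptic Hall algebra of Burban and Schiffmann \cite{BS}.
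An exceptional object on $X$ contributes a single dilogarithm to $\bfH$.
Our main result (Theorem \ref{th:main}) concerns split rational surfaces with a smooth anticanonical curve, for example the blow-up of $\bP^2$ in any number of points on a smooth cubic.
It determines $A_{\si,\vi}$ for all phases and all $\si$ in the connected component containing the geometric stability conditions.
At a suitable large volume point, each $A_{\si,\vi}$ comes from a canonical factor of an explicit product of $\rk K_0(X)$ dilogarithms.
The other points are reached by wall-crossing inside $\bfH$.
Neither $-K_X$ has to be nef, nor $\si$ geometric.
\medskip

The theorem has consequences for the ordinary counting invariants.
The number of semistable objects of any class is a rational function of $q$ and $|E(k)|$, which is the same over all extensions of $k$ (Theorem \ref{th:count}).
After division by the series of objects supported on $X\setminus E$, the generating series of these numbers does not depend on the position of the blown-up points (Theorem \ref{th:move}).
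We also obtain a closed formula for the series that determines the stability data of the quiver with potential of local $\bP^2$ (\S\ref{sec:QP}).
Our invariants are point counts. We do not lift the results to the Grothendieck ring of varieties.
\medskip

Several ingredients come from earlier work.
We rely on the decomposition of the Hall algebra of an elliptic curve due to Fr\u{a}\c{t}il\u{a} \cite{Fra} (see also \cite{KSV}).
Counting objects along relative Calabi--Yau functors, of which restriction to $E$ is an example, was developed by Gorsky and Haiden \cite{GH}.
The dilogarithms and their pentagon identity appear in \cite{GM,Zen}, and \cite{Zen} views this identity as a deformation of the simplest wall-crossing formula.
Restrictions to $E$ of filtrations by exceptional objects are used in \cite{BBG} to describe $X\setminus E$ for del Pezzo surfaces.
Our use of exceptional collections is modelled on the quiver regions of \cite{ABCH}.

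\subsection*{Plan of the paper}
In \S\ref{sec:wc} we prove the wall-crossing formula in the Hall algebra of an anticanonical curve.
In \S\ref{sec:eha} we introduce the algebra $\bfH$ and relate it to the derived Hall algebra of an elliptic curve.
In \S\ref{sec:rat} we determine the stability data on rational surfaces.
In \S\ref{sec:count} we apply this to the ordinary counting invariants.

\section{Wall-crossing formulas}\label{sec:wc}

\subsection{Some conventions}
Let $k=\mathbb F_q$, $k_m=\mathbb F_{q^m}$ and $s=-q^{1/2}$.
We write $\Hom^i(F,G)=\Hom(F,G[i])$ and
$$\chi_{\le j}(F,G)=\sum_{i\le j}(-1)^i\dim\Hom^i(F,G).$$
For full subcategories $\cE_1,\cE_2$ of a triangulated category, $\cE_1*\cE_2$ consists of the objects $C$ that fit into a triangle $F\to C\to G\to$ with $F\in\cE_1$ and $G\in\cE_2$.

Let $X$ be a smooth projective geometrically connected surface over $k$ and let $E\subset X$ be an effective anticanonical divisor, possibly singular or non-reduced.
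Let $\cD=D^b(\Coh X)$ and let $\Ga$ be its numerical Grothendieck group.
Stability conditions $\si=(Z,\cP)$ on $\cD$ are assumed to have the support property with respect to $\Ga$.
We write $\cP_I$ for the category of objects with HN phases in $I$, and $d(\si,\si')$ for the distance between the slicings \cite[\S6]{Bri}.

We call a semigroup $S\subset\Ga\setminus\{0\}$ \emph{strict} if it lies in a closed convex cone containing no line.
Every element of $S$ has finitely many decompositions into a sum of elements of $S$.
We order $S$ by setting $\ga<\ga'$ if $\ga'-\ga\in S$.
The series $g=1+\sum_{\ga\in S}g_\ga x^\ga$ with coefficients in an algebra form a group, where the $x^\ga$ are central and $x^\ga x^{\ga'}=x^{\ga+\ga'}$.
For a linear map $\theta:\Ga\to\bR$, induction on $S$ gives a unique factorization
$$g=g_+g_0g_-,$$
where the non-constant terms of the three factors have $\theta>0$, $\theta=0$ and $\theta<0$ respectively.
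We call $\pi_\theta(g)=g_0$ the \emph{slice} of $g$ (cf.\ \cite{KS2}, \cite[\S4.6]{Moz}).
We put
$$\theta(\si,\vi)=\operatorname{Im}(e^{-i\pi\vi}Z).$$

\subsection{Hall algebra of the anticanonical curve}
Let $H$ be the complex vector space spanned by the isomorphism classes $[V]$ of perfect complexes on $E$, with the product
\begin{equation}\label{eq:prod}
[V]\cdot[W]=s^{\chi(W,V)}q^{-\chi_{\le0}(W,V)}\sum_{\xi\in\Hom^1(W,V)}[C_\xi].
\end{equation}
Here $V\to C_\xi\to W\xrightarrow{\xi}V[1]$ is a triangle.
This is the derived Hall algebra of To\"en \cite{Toe}, written in the basis of \cite[\S6.1]{KS1} and twisted by the Euler form.
In particular, it is associative.

For $F\in\cD$, let $F_E$ be its derived restriction to $E$.
The triangle $F\otimes K_X\to F\to F\otimes^L\cO_E\to$ and Serre duality give an exact sequence
\begin{equation}\label{eq:les}
\dots\to\Hom^{2-i}(F,G)^\vee\to\Hom^i(G,F)\to\Hom^i(G_E,F_E)\to\Hom^{1-i}(F,G)^\vee\to\dots
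\end{equation}

We call a full subcategory $\cE\subset\cD$ containing $0$ \emph{finite} if the classes of its nonzero objects lie in a strict semigroup and each class contains finitely many objects up to isomorphism.
For such $\cE$ we define
\begin{equation}
A(\cE)=\sum_{F\in\cE}s^{\chi(F,F)}w(F)\,[F_E]\,x^{[F]},\qquad
w(F)=\frac{q^{-\chi_{\le-1}(F,F)}}{|\Aut F|},
\end{equation}
where the sum runs over isomorphism classes.

\begin{lemma}\label{lm:mult}
Let $\cE_1$, $\cE_2$ and $\cE_1*\cE_2$ be finite and let $\Hom^i(\cE_1,\cE_2)=0$ for $i\le0$. Then
$$A(\cE_1*\cE_2)=A(\cE_1)\cdot A(\cE_2).$$
\end{lemma}
\begin{proof}
By the assumption, the triangle $F\to C\to G\to$ with $F\in\cE_1$ and $G\in\cE_2$ is functorial in $C$.
Hence $C$ determines $F$ and $G$, and the elements $\xi\in\Hom^1(G,F)$ with $C_\xi\simeq C$ form one orbit of $\Aut F\times\Aut G$.
Let $\Sigma$ be the stabilizer of one of them.
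The complex $\RHom(C,C)$ has a filtration with factors $\RHom(G,F)$, $\RHom(F,F)\oplus\RHom(G,G)$ and $\RHom(F,G)$.
The last factor has no cohomology in degrees $\le0$, so we obtain an exact sequence of finite groups
\begin{multline*}
\dots\to\Hom^{-1}(C,C)\to\Hom^{-1}(F,F)\oplus\Hom^{-1}(G,G)\\
\to\Hom(G,F)\to\Aut C\to\Sigma\to1.
\end{multline*}
The alternating product of their orders gives
\begin{equation}\label{eq:riedt}
w(C)=w(F)w(G)\,q^{-\chi_{\le0}(G,F)}\cdot\#\{\xi\mid C_\xi\simeq C\}.
\end{equation}

By \eqref{eq:les}, the restriction map $\Hom^1(G,F)\to\Hom^1(G_E,F_E)$ is surjective.
The part of \eqref{eq:les} that ends with this map contains all nonzero groups $\Hom^j(F,G)^\vee$.
Therefore
$$\chi_{\le1}(G,F)=\chi_{\le1}(G_E,F_E)+\chi(F,G).$$
All fibres of the restriction map have the same size, and restriction commutes with cones. Hence
\begin{align*}
q^{-\chi_{\le0}(G,F)}\sum_{\xi\in\Hom^1(G,F)}[(C_\xi)_E]
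&=q^{-\chi(F,G)}q^{-\chi_{\le0}(G_E,F_E)}\sum_{\eta\in\Hom^1(G_E,F_E)}[C_\eta]\\
&=s^{-\chi(F,G)-\chi(G,F)}\,[F_E]\cdot[G_E],
\end{align*}
where we used $\chi(G_E,F_E)=\chi(G,F)-\chi(F,G)$.
We multiply this by $s^{\chi(\ga,\ga)}w(F)w(G)x^\ga$, where $\ga=[F]+[G]$, sum over $F$ and $G$, and apply \eqref{eq:riedt}.
\end{proof}

\subsection{Stability data associated to a stability condition}
We call a stability condition $\si=(Z,\cP)$ \emph{finite} if all categories $\cP_\vi$ are finite.
Its \emph{stability data} are the series $A_{\si,\vi}=A(\cP_\vi)$, $\vi\in\bR$.

\begin{lemma}\label{lm:slice}
Let $\si=(Z,\cP)$ be a stability condition and $\vi\in\bR$.
Let $\cX,\cY\subset\cD$ be subcategories closed under extensions such that
$$\cX[1]\subset\cX,\qquad\cY[-1]\subset\cY,\qquad\cX[1]\cap\cY=0,\qquad
\cP_{\ge\vi}\subset\cX,\qquad\cP_{\le\vi}\subset\cY.$$
If $\cE=\cX\cap\cY$ is finite, then $\cP_\vi$ is finite and $A(\cP_\vi)=\pi_{\theta(\si,\vi)}A(\cE)$.
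\end{lemma}
\begin{proof}
We have $\cP_\vi\subset\cE$.
Consider a triangle $F\to C\to G\to$ with $C\in\cE$.
Then $F$ is an extension of $C$ by $G[-1]$, and $G$ is an extension of $F[1]$ by $C$.
If $F\in\cP_{\ge\vi}$ and $G\in\cP_{\le\vi}$, it follows that $F,G\in\cE$.
Applying this twice, we obtain
$$\cE=(\cE\cap\cP_{>\vi})*\cP_\vi*(\cE\cap\cP_{<\vi}).$$
If $F\in\cP_{\ge\vi+1}$ and $G\in\cP_{<\vi+1}$, it follows that $F\in\cX[1]\cap\cY=0$.
Similarly, if $F\in\cP_{>\vi-1}$ and $G\in\cP_{\le\vi-1}$, then $G[1]\in\cX[1]\cap\cY=0$.
Thus $\cE\subset\cP_{(\vi-1,\vi+1)}$.
Therefore $\theta(\si,\vi)$ is positive, zero and negative on the nonzero objects of the three factors respectively.
Now we apply Lemma \ref{lm:mult}.
\end{proof}

\begin{theorem}\label{th:wc}
Let $\si=(Z,\cP)$ be a finite stability condition on $\cD$.
\begin{enumerate}
\item For any interval $I$ of length $<1$, the category $\cP_I$ is finite and
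$A(\cP_I)=\prod^{\to}_{\psi\in I}A_{\si,\psi}$,
where the phases decrease from left to right.
\item Every stability condition $\si'$ with $d(\si,\si')<\frac14$ is finite, and for all $\vi\in\bR$
$$A_{\si',\vi}=\pi_{\theta(\si',\vi)}\Bigl(\prod^{\to}_{|\psi-\vi|\le1/4}A_{\si,\psi}\Bigr).$$
\end{enumerate}
In particular, the stability data of $\si$ determine the stability data on the whole connected component of $\si$.
\end{theorem}
\begin{proof}
By the support property, the classes of semistable objects with phases in $I$ generate a strict semigroup \cite[\S2]{Moz}.
Hence objects of $\cP_I$ of a given class have finitely many HN types, and there are finitely many objects of each type.
The product formula follows, one coefficient at a time, from Lemma \ref{lm:mult}.
For the second statement we apply Lemma \ref{lm:slice} to $\si'$, with $\cX=\cP_{\ge\vi-1/4}$ and $\cY=\cP_{\le\vi+1/4}$.
\end{proof}

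The second statement has the form of the defining condition of a wall-crossing structure \cite{KS2}, \cite[\S4.6]{Moz}.
The only property of the restriction functor used in the proof is \eqref{eq:les}, so the theorem also holds for other relative Calabi--Yau functors of dimension $2$.

\begin{remark}\label{rm:torus}
Let $\int:H\to\bC$ be the linear map with $\int[V]=1$. Then
$$\bar A_{\si,\vi}=\int A_{\si,\vi}=\sum_{F\in\cP_\vi}\frac{s^{\chi(F,F)}}{|\Aut F|}x^{[F]}$$
is the point-counting version of the stability data of \cite{Moz}.
By \eqref{eq:prod},
\begin{equation}\label{eq:int}
\int[V]\cdot[W]=s^{\chi(V,W)}\qquad\text{if }\Hom^i(W,V)=0\text{ for }i\ge2.
\end{equation}
In the situation of Lemma \ref{lm:mult}, we have $\Hom^i(G_E,F_E)\simeq\Hom^i(G,F)$ for $i\ge2$.
So if $\si$ has global dimension $\le2$, then $\int$ turns Theorem \ref{th:wc}(1) into the formula of \cite[\S5.4]{Moz} in the quantum torus.
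That formula fails in general.
On $\bP^2$, take the heart with simple objects $\cO,\ \Omega(1)[1],\ \cO(-1)[2]$ and give them decreasing phases.
Then in the class $[\cO]+[\cO(-1)]$ its two sides differ by the factor $q^3$.
\end{remark}

\section{Derived elliptic Hall algebra}\label{sec:eha}
In this section $E$ is an elliptic curve over $k$ with origin $o$.
By Serre duality, \eqref{eq:prod} becomes
\begin{equation}\label{eq:sym}
[V]\cdot[W]=s^{-\chi_{\le0}(V,W)-\chi_{\le0}(W,V)}\sum_{\xi\in\Hom^1(W,V)}[C_\xi].
\end{equation}
Thus the split extension contributes equally to $[V]\cdot[W]$ and $[W]\cdot[V]$.

\subsection{Semistable objects}
We have $K_0(E)=\bZ^2\oplus E(k)$.
The first component of an object $V$ is $(r,d)=(\rk V,\deg V)$.
The second is the point $z(V)$ such that $\det V\simeq\cO(z(V)+(d-1)o)$.

Let $\Lambda$ be the set of nonzero vectors $v=(r,d)\in\bZ^2$ equipped with a \emph{phase} $\vi(v)\in\bR$ such that $-d+ir\in\bR_{>0}e^{i\pi\vi(v)}$.
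For $v\in\Lambda$ and $j\ge1$, the element $jv$ has the same phase, and $v[1]$ is the opposite vector with phase $\vi(v)+1$.
We write $a\prec b$ if $\vi(a)<\vi(b)<\vi(a)+1$.
In this case $\det(a,b)>0$, and we give $a+b$ the phase between $\vi(a)$ and $\vi(b)$.

Every object of $D^b(\Coh E)$ is the direct sum of its HN factors for the central charge $-d+ir$.
For primitive $c\in\Lambda$, the category of semistable objects of phase $\vi(c)$ is equivalent to the category of torsion sheaves.
The equivalences come from the group generated by the spherical twists in $\cO$ and $\cO_o$, which preserves $z(V)$ and acts transitively on the primitive elements of $\Lambda$ (see \cite[\S1]{BS}).
The stable objects $V(c,z)$ of this phase are thus indexed by the closed points $z\in E$.
For $z\in E(k)$, the class of $V(c,z)$ in $K_0(E)$ is $(c,z)$.

The self-extensions of $V(c,z)$ span a copy of the classical Hall algebra with parameter $q_z=q^{\deg z}$.
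We recall its standard properties \cite[Ch.~III]{Mac}, \cite[\S4]{BS}.
It is the polynomial ring in power sums $p_j=p_j(c,z)$, $j\ge1$.
They are primitive for Green's coproduct, and
\begin{equation}\label{eq:mac}
(p_i,p_j)=\frac{j\,\delta_{ij}}{q_z^j-1},\qquad\int p_j=\frac1{q_z^j-1},
\end{equation}
where $(\cdot,\cdot)$ is Green's pairing.
For $z\in E(k)$ and $V=V(c,z)$, we have
\begin{equation}\label{eq:D}
D(V,x):=\sum_{j\ge0}\frac{s^{j^2}[V^{\oplus j}]}{|\GL_j(k)|}x^j=\exp\Bigl(-\sum_{j\ge1}\frac{q^{j/2}p_j}jx^j\Bigr).
\end{equation}

For a character $\lambda$ of $E(k_m)$, we define
$$Q(c,\lambda)=(q^{-m/2}-q^{m/2})\sum_{z\in E(k_m)}\lambda(z)\,p_{m/\deg z}(c,z).$$
This element depends only on the Frobenius orbit of $\lambda$.
A character $\rho$ of $E(k_n)$ is called \emph{primitive of degree $n$} if its orbit has $n$ elements.
By Lang's theorem, every character of $E(k_m)$ is the composition of the norm map with a unique primitive character of some degree $n\mid m$.
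From now on $\rho$ runs over representatives of the orbits of primitive characters, and $n$ is its degree.
We put
$$P^\rho_{jc}=Q(c,\rho\circ\mathrm{Nm}_{k_{jn}/k_n}),\qquad j\ge1.$$
The element $P^\rho_v$ is supported on semistable objects of class $nv$.

A monomial in these elements is called \emph{ordered} if the phases weakly decrease from left to right.
We do not distinguish monomials that differ by the order of factors of equal phase.
By \eqref{eq:sym} and Fourier inversion, the ordered monomials form a basis of $H$.
Each of them is supported on objects of a single HN type.

\begin{theorem}[Fr\u{a}\c{t}il\u{a} {\cite[Theorem 5.2]{Fra}}]\label{th:fra}
Let $H^+\subset H$ be the Hall algebra of $\Coh E$, and let $H^\rho$ be the subalgebra generated by the $P^\rho_v$ with $\vi(v)\in(0,1]$.
Then the algebras $H^\rho$ commute with each other, and $H^+$ is their restricted tensor product.
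\end{theorem}

It follows that $H^\rho$ is spanned by the ordered monomials in its generators, since the products of such monomials over all $\rho$ already span $H^+$.

\subsection{Generators and relations}
Consider the following functions of $m\ge1$:
$$\mathbf q(m)=q^m,\qquad\mathbf e(m)=|E(k_m)|,\qquad M_j(m)=(1-q^{-jm})\,|E(k_{jm})|.$$
Each $M_j$ is a polynomial in $\mathbf q^{\pm1}$ and $\mathbf e$.
Let $R$ be the ring of functions generated over $\bQ$ by $\mathbf q^{\pm1}$, $\mathbf e$ and all $M_j^{-1}$.
It has Adams operations $(\psi_jf)(m)=f(jm)$, which define the plethystic exponential
$\Exp(\sum f_\ga x^\ga)=\exp(\sum_{j,\ga}\frac1j\psi_j(f_\ga)x^{j\ga})$.

We define the \emph{derived elliptic Hall algebra} $\bfH$ to be the $\bZ^2$-graded $R$-algebra generated by $P_v$, $v\in\Lambda$, with the following relations.
\begin{enumerate}
\item[(R1)] $[P_a,P_b]=0$ if $\vi(a)=\vi(b)$ or $|\vi(a)-\vi(b)|>1$.
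\item[(R2)] $[P_{ic},P_{jc[1]}]=\delta_{ij}\,jM_j$ for primitive $c$.
\item[(R3)] If $a\prec b$ and $\det(a,b)=1$, then
$$[P_{ja},P_b]=(-1)^{j-1}M_jP_{ja+b},\qquad[P_a,P_{jb}]=(-1)^{j-1}M_jP_{a+jb}.$$
\item[(R4)] If $a\prec b$, $a+b=jc$ and $\det(a,c)=1$, then $[P_a,P_b]=M_1e_j(c)$, where
$$\sum_{j\ge0}e_j(c)x^j=\exp\Bigl(\sum_{j\ge1}\frac{(-1)^{j-1}}jP_{jc}x^j\Bigr).$$
\end{enumerate}
For primitive $c\in\Lambda$, we define the \emph{dilogarithm}
$$\bfE_c(x)=\exp\Bigl(\sum_{j\ge1}\frac{P_{jc}}{jM_j}x^j\Bigr).$$
Let $\bfE^\rho_c(x)$ be obtained from it by substituting $P^\rho_{jc}$ for $P_{jc}$ and $M_j(n)$ for $M_j$.
For $z\in E(k)$, Fourier inversion on $E(k_m)$ gives
$$-q^{m/2}p_m(c,z)=M_1(m)^{-1}\sum_\lambda\lambda(z)^{-1}Q(c,\lambda).$$
Each $\rho$ of degree $n\mid m$ accounts for $n$ characters $\lambda$, and for them $\lambda(z)=\rho(z)^{m/n}$.
Hence \eqref{eq:D} becomes
\begin{equation}\label{eq:dilog}
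D(V(c,z),x)=\prod_\rho\bfE^\rho_c\bigl(\rho(z)^{-1}x^n\bigr).
\end{equation}

Relations of type (R3) and (R4) are due to \cite{BS,Fra}.
We derive them here from Theorem~\ref{th:fra}, since the signs matter in what follows.

\begin{lemma}\label{lm:rel}
The elements $P^\rho_a$ and $P^{\rho'}_b$ commute if $\rho\ne\rho'$.
For fixed $\rho$, the elements $P^\rho_v$ satisfy {\rm(R1)--(R4)} with $M_j$ replaced by $M_j(n)$.
\end{lemma}
\begin{proof}
Elements of equal phase commute.
If two phases differ by more than $1$, then $\Hom^1$ vanishes in both directions, and the elements commute by \eqref{eq:sym}.
If they differ by less than $1$, then an autoequivalence moves both into $(0,1]$, where Theorem \ref{th:fra} applies.

For semistable $V,W$ of the same phase, \eqref{eq:sym} gives
$$[V]\cdot[W[1]]=\sum_{f:W\to V}[(\ker f)[1]]\cdot[\operatorname{coker}f].$$
This is the relation of the Heisenberg double \cite{Kap}.
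For primitive elements it reads $[p,p'[1]]=(p,p')$.
We have $V(c,z)[1]=V(c[1],-z)$.
So for characters $\lambda,\lambda'$ of $E(k_m)$ we obtain from \eqref{eq:mac}
$$[Q(c,\lambda),Q(c[1],\lambda')]=(1-q^{-m})\sum_{i\in\bZ/m}\ \sum_{z\in E(k_m)}\lambda(z)\lambda'(\mathrm{Fr}^iz)^{-1},$$
while the commutator is zero for characters of different groups $E(k_m)$.
The right side is $M_1(m)$ times the number of $i$ with $\lambda'\circ\mathrm{Fr}^i=\lambda$.
This proves the first statement, (R1) and (R2).

Let $a\prec b$ and $\det(a,b)=1$.
Put $V=V(a,o)$, $W=V(b,o)$ and $C=V(a+b,o)$.
Then $\RHom(W,V)=k[-1]$.
An extension of $W^{\oplus(j+r)}$ by $V^{\oplus(i+r)}$ is a matrix, and if this matrix has rank $r$, then the middle term is $V^{\oplus i}\oplus C^{\oplus r}\oplus W^{\oplus j}$.
The number of such matrices is
$$q^{-ir-jr}\frac{|\GL_{i+r}|\,|\GL_{j+r}|}{|\GL_i|\,|\GL_r|\,|\GL_j|}.$$
This implies the pentagon identity
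$$D(V,x)D(W,y)=D(W,y)D(C,xy)D(V,x),$$
as on both sides the middle term has the coefficient $s^{i^2+j^2+r^2-ir-jr-ij}/(|\GL_i|\,|\GL_r|\,|\GL_j|)$.
We can assume that the phases lie in $(0,1]$.
By Theorem \ref{th:fra} there is a homomorphism $H^+\to H^\rho$ that kills the generators of the other factors.
Applying it and using \eqref{eq:dilog}, we obtain
$$\bfE^\rho_a(x)\bfE^\rho_b(y)=\bfE^\rho_b(y)\bfE^\rho_{a+b}(xy)\bfE^\rho_a(x).$$
In the rest of the proof we omit $\rho$ and write $M_j$ for $M_j(n)$.
The coefficient of $y$ gives $\bfE_a(x)P_b\bfE_a(x)^{-1}=P_b+xP_{a+b}$, and the same holds with $ia+b$ in place of $b$.
So on the span of the $P_{ia+b}$ we have $\operatorname{ad}\log\bfE_a(x)=\log(1+x\tau)$, where $\tau$ increases $i$ by one.
This is the first relation in (R3).
The second follows in the same way from the coefficient of $x$.

To prove (R4), fix $a\prec c$ with $\det(a,c)=1$.
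For $j\in\bZ$, let $b_j$ be the vector $jc-a$ with the phase such that $c\prec b_j$, and let $U_j=[P_a,P_{b_j}]$.
Then $U_j=0$ for $j<0$ and $U_0=M_1$.
Let $j>0$.
By Theorem \ref{th:fra}, $U_j$ is a combination of ordered monomials $P_{v_1}\cdots P_{v_l}$ with the same $\rho$.
They are supported on extensions of objects of phase $\vi(b_j)$ by objects of phase $\vi(a)$.
Hence $v_i=t_ia+u_ib_j$ with $t_i,u_i\ge0$ and $\sum t_i=\sum u_i=1$.
Since $t_i-u_i=\det(v_i,c)$ is an integer, either all $v_i$ are multiples of $c$, or the monomial is $P_{b_j}P_a$.
An extension of the latter HN type splits, so this monomial does not occur in the commutator.
Thus $U_j$ is a polynomial in the $P_{ic}$ without constant term.

The element $P_{ic[1]}$ commutes with $P_a$, and $[P_{b_j},P_{ic[1]}]=(-1)^{i-1}M_iP_{b_{j-i}}$ by (R3).
Together with (R2), this gives
$$iM_i\frac{\partial U_j}{\partial P_{ic}}=[U_j,P_{ic[1]}]=(-1)^{i-1}M_iU_{j-i}.$$
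The polynomials $M_1e_j(c)$ satisfy the same equations, and (R4) follows by induction on $j$.
\end{proof}

\begin{lemma}\label{lm:pbw}
The ordered monomials in the $P_v$ form a basis of $\bfH$ over $R$.
\end{lemma}
\begin{proof}
Up to rescaling of the generators, (R1), (R3) and (R4) in a half-plane are the relations of the elliptic Hall algebra.
It is proved in \cite[\S5]{BS} that they express $P_aP_b$, for $a\prec b$, as a combination of ordered monomials with phases in $[\vi(a),\vi(b)]$.
The proof is an induction on $\det(a,b)$ that divides only by integers and by the $M_j$, so it applies over $R$.

Put $\ell(a,b)=\det(a,b)$ if $a\prec b$, and $\ell(a,b)=0$ otherwise.
Define the area of a monomial $P_{v_1}\cdots P_{v_l}$ to be $\sum_{i<j}\ell(v_i,v_j)$.
On a sector of angle $<\pi$, each of the functions $\ell(u,\cdot)$ and $\ell(\cdot,u)$ is zero or the positive part of a linear function, hence is convex and homogeneous.
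Therefore rewriting two adjacent factors with $a\prec b$ decreases the area.
Exchanging adjacent factors with $\vi(b)\ge\vi(a)+1$ preserves the area and decreases the number of inversions.
It may also add a shorter monomial of no greater area.
By induction on the area, the length and the number of inversions, the ordered monomials span $\bfH$.

To see that they are independent, we apply Lemma \ref{lm:rel} to the trivial character over each field $k_m$.
\end{proof}

\subsection{Universal series}
Assume now that $E\subset X$ is an anticanonical curve and that $\Ga=K_0(X)$ does not change under extensions of $k$.
For $\ga\in\Ga$, we write $\ga|_E=(v(\ga),z(\ga))\in\bZ^2\oplus E(k)$, and we put
$$\Ga_0=\{\ga\in\Ga\mid\ga|_E=0\}.$$
A \emph{universal series} is a series $\bfA=1+\sum_{\ga\in S}\bfA_\ga x^\ga$, where $S$ is strict and $\bfA_\ga\in\bfH$ has degree $v(\ga)$.
By Lemma \ref{lm:rel}, there are ring homomorphisms $\iota_\rho$ with commuting images given by
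$$f\mapsto f(n)\quad(f\in R),\qquad P_v\mapsto P^\rho_v,\qquad x^\ga\mapsto\rho(z(\ga))^{-1}x^{n\ga}.$$
We define the \emph{realization} of $\bfA$ to be
\begin{equation}
\Theta(\bfA)=\prod_\rho\iota_\rho(\bfA).
\end{equation}
The product converges, as there are finitely many $\rho$ of each degree.
The map $\Theta$ is multiplicative.
It preserves the three sign conditions that define $\pi_\theta$, so it commutes with slices.
We denote by $\Theta_m$ the same map for the curve $E$ over $k_m$, where $f\in R$ is sent to $f(mn)$.

Let $\bfA^\circ$ be the coefficient of the empty monomial in $\bfA$.
It is a series over $R$, so we can write $\bfA^\circ=\Exp(\sum f_\ga x^\ga)$.
Regrouping the characters as in the proof of \eqref{eq:dilog}, we find
\begin{equation}\label{eq:scalar}
\log\Theta(\bfA^\circ)=\sum_{j,\ga}\frac{f_\ga(j)}jx^{j\ga}\sum_{\lambda\in E(k_j)^\vee}\lambda(z(\ga))^{-1}
=\sum_{j\ge1}\sum_{\ga\in\Ga_0}\frac{\mathbf e(j)f_\ga(j)}jx^{j\ga}.
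\end{equation}
We call $\bfA$ \emph{reduced} if $\bfA^\circ$ is supported on $\Ga_0$.
By \eqref{eq:scalar}, the reduced series
$$\red\bfA=\bfA\cdot\Exp\Bigl(-\sum_{\ga\notin\Ga_0}f_\ga x^\ga\Bigr)$$
has the same realizations as $\bfA$.

\begin{lemma}\label{lm:inj}
A reduced series $\bfA$ is determined by the series $\Theta_m(\bfA)$, $m\ge1$.
It is supported on the semigroup $S'$ generated by their supports.
\end{lemma}
\begin{proof}
Let $h\in\bfH$ have degree $v(\ga)$, and let its coefficient of the empty monomial be zero unless $\ga\in\Ga_0$.
We claim that $h=0$ if $\sum_{\deg\rho=1}\iota_\rho(hx^\ga)=0$ over every $k_m$.
Indeed, the non-empty ordered monomials for different $\rho$ are linearly independent, and the coefficient of the empty monomial is multiplied by $|E(k_m)|$.

Suppose that $\ga\notin S'$ is minimal with $\bfA_\ga\ne0$.
The terms of smaller degree contribute to $\Theta_m(\bfA)$ only in degrees from $S'$.
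So the claim applies to $h=\bfA_\ga$, which is a contradiction.
If two reduced series have the same realizations, we apply the claim to the difference of their coefficients in a minimal degree where they differ.
\end{proof}

\section{Stability data on rational surfaces}\label{sec:rat}
Let $X$ be a \emph{split} rational surface over $k$ with a smooth anticanonical curve $E$.
By this we mean that $X$ is $\bP^1\times\bP^1$, the Hirzebruch surface $\mathbb F_2$, or the blow-up of $\bP^2$ in any number of rational points of a smooth cubic, possibly infinitely near.
Every rational surface with a smooth anticanonical curve becomes split over a finite extension of $k$.
The group $\Ga=K_0(X)$ does not change under extensions of $k$.

A stability condition $\si$ on $\cD$ induces one over $k_m$, for which an object is semistable of phase $\vi$ if and only if its direct image to $X$ is \cite{Sos}.
This operation preserves the constant in the support property and does not increase distances.
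We denote the corresponding stability data by $A^{(m)}_{\si,\vi}$.

\subsection{Exceptional collections}\label{sec:exc}
Let $T_1,\dots,T_N$ be a full exceptional collection in $\cD$, not necessarily strong, and let $T=\bigoplus T_i$.
The dual objects $S_i=L_{T_1}\cdots L_{T_{i-1}}T_i$ are defined by the mutations $L_FG=\operatorname{cone}(\RHom(F,G)\otimes F\to G)$.
They satisfy $\RHom(T_i,S_j)=k^{\delta_{ij}}$, and $\RHom(S_i,S_j)=0$ for $i<j$.

By \eqref{eq:les}, we have $\End(S_i|_E)=k$.
Hence $S_i|_E=V(c_i,z_i)$ for some primitive $c_i\in\Lambda$ and $z_i\in E(k)$.
Also by \eqref{eq:les}, the above mutations restrict to spherical twists on $E$.
So the $c_i$ are determined by the elements of $\Lambda$ attached to the objects $T_j|_E$.
We define
\begin{equation}
\bfE_T=\bfE_{c_1}(x^{[S_1]})\cdots\bfE_{c_N}(x^{[S_N]}),\qquad
\cE_T=\{F\in\cD\mid\Hom^i(T,F)=0\ \forall i\ne0\}.
\end{equation}
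We say that $T$ is \emph{adapted} to $(\si,\vi)$ if
$$\vi^+_\si(T\otimes K_X)<\vi-1<\vi^-_\si(T).$$

\begin{lemma}\label{lm:adapted}
The category $\cE_T$ is finite and $A(\cE_T)=\Theta(\bfE_T)$.
If $T$ is adapted to $(\si,\vi)$, then $\cP_\vi$ is finite over every $k_m$ and
$$A^{(m)}_{\si,\vi}=\Theta_m(\pi_{\theta(\si,\vi)}\bfE_T).$$
\end{lemma}
\begin{proof}
Every $F\in\cD$ has a filtration with factors $\RHom(T_i,F)\otimes S_i$.
Hence
$$\cE_T=\add S_1*\dots*\add S_N,$$
and this category is finite.
By Lemma \ref{lm:mult} and \eqref{eq:dilog}, we have $A(\cE_T)=\prod_iD(S_i|_E,x^{[S_i]})=\Theta(\bfE_T)$.

Let $\cX$ and $\cY$ consist of the objects $F$ with $\Hom^i(T,F)=0$ for $i>0$ and for $i<0$ respectively.
Then $\cX\cap\cY=\cE_T$, and $\cX[1]\cap\cY=0$ as $T$ generates $\cD$.
The inequality $\vi^-_\si(T)>\vi-1$ implies $\cP_{\le\vi}\subset\cY$.
For $F\in\cP_{\ge\vi}$ and $i>0$, we have
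$$\Hom^i(T,F)^\vee=\Hom(F,T\otimes K_X[2-i])=0,$$
hence $\cP_{\ge\vi}\subset\cX$.
Now we apply Lemma \ref{lm:slice}.
The collection remains adapted over $k_m$, where the same argument applies.
\end{proof}

\subsection{Large volume}
For real divisors $\beta,\om$ with $\om$ ample, let $\si_{\beta,\om}$ be the geometric stability condition with the central charge $-\int_Xe^{-\beta-i\om}\operatorname{ch}$ (see \cite{AB}, \cite[\S6]{MS}).
Its construction depends on the characteristic only through the Bogomolov inequality, which holds on $X$.
Indeed, a slope stable bundle $L$ over $\bar k$ has $\mathrm{Ext}^2(L,L)=0$ since $K_X\om<0$, so its discriminant is $(\rk L)^2-\chi(L,L)\ge0$.
The $\si_{\beta,\om}$ form a connected family.
Let $\Stab^\dagger(X)$ be the connected component of the space of stability conditions that contains it.

We will use the following standard consequence of the description of walls as a bounded family of nested semicircles \cite{Maci}, \cite[\S6]{MS}.
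If $\om$ is integral and $L$ is a $\mu_\om$-stable vector bundle, then there exists $t_0$ such that $L$ is $\si_{b\om,t\om}$-semistable for all $b\in\bR$ and $t\ge t_0$.

We choose a primitive integral ample class $\om$ and a full exceptional collection $T$ of $\mu_\om$-stable bundles with slopes in $[0,-K_X\om-2]$, as follows (see \cite{HP} for the collections of line bundles).
\begin{enumerate}
\item On $\bP^2$ we take $\cO,\ T_{\bP^2}(-1),\ \cO(1)$ and the class $h$ of a line.
\item On $\bP^1\times\bP^1$ and $\mathbb F_2$ we write $-K_X=2f+2g$, where $f$ is a fibre. We take $\cO$, $\cO(f)$, $\cO(g)$, $\cO(f+g)$ and any primitive ample $\om$.
\item On a blow-up of $\bP^2$ with total exceptional divisors $D_1,\dots,D_l$, $l\ge1$, we take
$$\cO,\ \cO(D_l),\ \dots,\ \cO(D_1),\ \cO(h),\ \cO(2h).$$
Adding a large multiple of $h$ to an integral ample class, we find a primitive ample class $\om=ah-\sum b_iD_i$ with $a\ge\sum b_i+2$.
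The slopes lie in $[0,2a]$, and $-K_X\om=3a-\sum b_i$.
\end{enumerate}

\begin{lemma}\label{lm:volume}
Let $t\gg0$. Then for every $\vi\in\bR$, some shift of a twist of $T$ by a line bundle is adapted to $(\si_{0,t\om},\vi)$.
\end{lemma}
\begin{proof}
The intersection form is unimodular, so there are line bundles $N_j$, $j\in\bZ$, with $N_j\cdot\om=j$ and $N_{j+\om^2}=N_j(\om)$.
The summands $L$ of all $T\otimes N_j$ and $T\otimes N_j\otimes K_X$ form finitely many orbits under twisting by $\cO(\om)$.
This twist translates $\beta$ by $\om$, so all of them are $\si_{0,t\om}$-semistable for $t\gg0$.
Their phases lie in $(-1,1)$, and
$$\frac{Z(L)}{\rk L}=\frac{\om^2}2\Bigl(t+i\frac{\mu_\om(L)}{\om^2}\Bigr)^2+\kappa(L),\qquad
\kappa(L)=\frac{\mu_\om(L)^2}{2\om^2}-\frac{\operatorname{ch}_2L}{\rk L}.$$
The number $\kappa(L)$ is invariant under twisting by $\cO(\om)$, hence bounded.
Therefore, uniformly for $|\mu_\om(L)|\le3t\om^2$, the phase of $L$ is
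$$f(\mu_\om(L))+O(t^{-2}),\qquad f(\mu)=\frac2\pi\arctan\frac\mu{t\om^2}.$$
In this range $f'$ is bounded below by a positive constant times $t^{-1}$.

Let $|j|\le2t\om^2$.
The summands of $T\otimes N_j$ have slopes $\ge j$, and those of $T\otimes N_j\otimes K_X$ have slopes $\le j-2$.
So for $t\gg0$ the collection $T\otimes N_j$ is adapted to all $\vi$ with
$$f(j-\tfrac32)\le\vi-1\le f(j-\tfrac12).$$
These intervals cover $[-\frac12,\frac12]$.
The other phases are obtained by shifts.
\end{proof}

\subsection{Determination of the stability data}

\begin{theorem}\label{th:main}
Let $X$ be a split rational surface with a smooth anticanonical curve.
Then every $\si\in\Stab^\dagger(X)$ is finite over all $k_m$, and for every $\vi\in\bR$ there is a unique reduced universal series $\bfA_{\si,\vi}$ such that
$$A^{(m)}_{\si,\vi}=\Theta_m(\bfA_{\si,\vi})\qquad\forall m\ge1.$$
These series are determined by the following two rules.
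\begin{enumerate}
\item If a full exceptional collection $T$ is adapted to $(\si,\vi)$, then
$$\bfA_{\si,\vi}=\red\pi_{\theta(\si,\vi)}\bigl(\bfE_{c_1}(x^{[S_1]})\cdots\bfE_{c_N}(x^{[S_N]})\bigr).$$
For the stability condition of Lemma \ref{lm:volume}, this applies to every phase.
\item If $d(\si,\si')<\frac14$, then
$$\bfA_{\si',\vi}=\red\pi_{\theta(\si',\vi)}\Bigl(\prod^{\to}_{|\psi-\vi|\le1/4}\bfA_{\si,\psi}\Bigr).$$
\end{enumerate}
\end{theorem}
\begin{proof}
Uniqueness follows from Lemma \ref{lm:inj}, and rule (1) follows from Lemma \ref{lm:adapted}.
Let $U\subset\Stab^\dagger(X)$ be the set of $\si$ that are finite over all $k_m$ and for which all series $\bfA_{\si,\vi}$ exist.
It is non-empty by Lemma \ref{lm:volume}.

Let $\si\in U$ and $d(\si,\si')<\frac14$.
By Lemma \ref{lm:inj}, the series $\bfA_{\si,\psi}$ is supported on the semigroup generated by the classes of semistable objects of phase $\psi$ over the fields $k_m$.
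These classes satisfy the support property with a single constant.
So the product in rule (2) is a well-defined universal series.
The maps $\Theta_m$ commute with products and slices and are not affected by $\red$.
By Theorem \ref{th:wc}, $\si'$ is finite over $k_m$ and the right side of rule (2) has the realization $A^{(m)}_{\si',\vi}$.
Thus $\si'\in U$ and rule (2) holds.

It follows that $U$ is open and closed, hence $U=\Stab^\dagger(X)$.
Every point is reached from the one of Lemma \ref{lm:volume} in finitely many steps of length $<\frac14$.
\end{proof}

\section{Relation to ordinary counting invariants}\label{sec:count}
We keep the assumptions of \S\ref{sec:rat}.

\subsection{Counting semistable objects}
Recall the series $\bar A_{\si,\vi}$ of Remark \ref{rm:torus}.
Let $\bar A^\circ_{\si,\vi}$ be the analogous series of semistable objects supported on $X\setminus E$.
It is the coefficient of $[0]$ in $A_{\si,\vi}$.

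Let $\iota_1$ correspond to the trivial character of $E(k)$, and let $\mathcal I=\int\circ\,\iota_1$.
By \eqref{eq:mac}, we have $\int P^\rho_v=0$ for nontrivial $\rho$.
By \eqref{eq:int}, the map $\int$ then kills every ordered monomial that involves a nontrivial $\rho$.
The same formulas give, for an ordered monomial,
\begin{equation}\label{eq:I}
\mathcal I(P_{v_1}\cdots P_{v_l})=s^{\sum_{i<j}\det(v_i,v_j)}\prod_i\bigl(-q^{-m_i/2}|E(k_{m_i})|\bigr),\qquad m_i=\gcd(v_i).
\end{equation}
It follows that, for any universal series,
\begin{equation}\label{eq:total}
\int\Theta(\bfA)=\mathcal I(\bfA)\prod_{\rho\ne1}\iota_\rho(\bfA^\circ)=\mathcal I(\bfA/\bfA^\circ)\cdot\Theta(\bfA^\circ).
\end{equation}

\begin{theorem}\label{th:count}
Let $\si\in\Stab^\dagger(X)$, $\vi\in\bR$ and $\bfA=\bfA_{\si,\vi}$. Then
$$\bar A^\circ_{\si,\vi}=\Theta(\bfA^\circ),\qquad
\bar A_{\si,\vi}=\mathcal I(\bfA/\bfA^\circ)\cdot\bar A^\circ_{\si,\vi}.$$
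For every $\ga\in\Ga$, there exists $f\in R$ such that for all $m\ge1$
$$\sum_F\frac1{|\Aut F|}=f(m),$$
where $F$ runs over the $\si$-semistable objects over $k_m$ of class $\ga$ and phase $\vi$.
\end{theorem}
\begin{proof}
The two formulas follow from Theorem \ref{th:main} and \eqref{eq:total}, and they hold over every $k_m$.
By \eqref{eq:scalar} and \eqref{eq:I}, it remains to check that no odd power of $q^{1/2}$ is left after dividing the coefficient of $x^\ga$ by $s^{\chi(\ga,\ga)}$.
Modulo $2$, we have $\gcd(a+b)\equiv\gcd(a)+\gcd(b)+\det(a,b)$, where $\gcd(0)=0$.
So the exponent of $q^{1/2}$ in \eqref{eq:I} has the parity of $\gcd(v(\ga))$.
The functions $\gcd(v(\ga))$ and $\chi(\ga,\ga)$ are quadratic refinements of the same bilinear form modulo $2$.
They agree on the basis $[S_i]$, hence everywhere.
\end{proof}

\begin{corollary}
Let $\alpha,\bar\alpha$ be the Frobenius eigenvalues of $E$.
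Assume that all semistable objects of class $\ga$ and phase $\vi$ are geometrically stable and are parametrized by a variety $\mathcal M$, possibly singular or reducible.
Then the zeta function of $\mathcal M$ is a finite product of factors $(1-\alpha^i\bar\alpha^jt)^{\pm1}$ with $i,j\in\bZ$.
\end{corollary}
\begin{proof}
The functions $m\mapsto\sum_un_uu^m$ form the group ring $\bQ[\bC^*]$, and $m\mapsto|\mathcal M(k_m)|$ is one of them.
By the theorem, its product with some $M_{j_1}\cdots M_{j_l}$ lies in the group ring of $\langle\alpha,\bar\alpha\rangle$.
Each $M_j$ is a product of elements $1-[u]$ of this subring with $|u|\ne1$, and these are not zero divisors in $\bQ[\bC^*]$.
Hence the components of our function in the nontrivial cosets of $\langle\alpha,\bar\alpha\rangle$ vanish.
\end{proof}

\subsection{Moving the points}
Let $X$ and $X'$ be blow-ups of $\bP^2$ in the same number of rational points, possibly infinitely near, of the same smooth cubic $E$.
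We identify their Picard groups and Grothendieck groups using the classes $h$ and $D_i$.

\begin{theorem}\label{th:move}
Let $\beta,\om$ be real divisors with $\om$ ample on both $X$ and $X'$, and let $\si=\si_{\beta,\om}$.
Then for every phase $\vi$, the series $\bar A_{\si,\vi}/\bar A^\circ_{\si,\vi}$ is the same for $X$ and $X'$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:count}, it is enough to show that the two series $\bfA_{\si,\vi}$ differ by a factor with coefficients in $R$.
We can choose the class $\om_0$, the number $t$ and the twists in Lemma~\ref{lm:volume} to be the same for both surfaces.
Then the products $\bfE_T$ coincide by \S\ref{sec:exc}, and the claim holds at $(0,t\om_0)$ by rule (1).

We join $(0,t\om_0)$ to $(\beta,\om)$ by a segment and divide it into steps of length $<\frac14$ for both surfaces.
The central charges are the same along the segment, so at each step the series for both surfaces live in a common strict semigroup.
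A series over $R$ is central, and its three factors with respect to any $\theta$ are series over $R$.
Therefore rule (2) preserves the claim.
\end{proof}

\subsection{Relation to quivers with potentials}\label{sec:QP}
If the collection $T$ is strong, then $\cE_T$ is the category of modules over $\End(T)^{\mathrm{op}}$.
Lemma \ref{lm:adapted} and \eqref{eq:total} give a closed formula for the number of these modules:
\begin{equation}\label{eq:mod}
\sum_{F\in\cE_T}\frac{s^{\chi(F,F)}}{|\Aut F|}x^{[F]}=\mathcal I(\bfE_T/\bfE_T^\circ)\cdot\Theta(\bfE_T^\circ).
\end{equation}
Let $X=\bP^2$ and $T=\cO\oplus\cO(1)\oplus\cO(2)$.
By \cite[\S8.5]{Moz}, the left side is the point count of the series $A_0^{Q,W}$ of the quiver with potential of local $\bP^2$.
Its factorizations in the quantum torus give the stability data of this quiver for all stability functions.
Here
$$\bfE_T=\bfE_a(x_1)\bfE_b(x_2)\bfE_c(x_3),\qquad a=(1,0),\quad b=(-2,3),\quad c=(1,-3),$$
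with $a\prec b$ and $c=(a+b)[1]$.

\begin{example}
Let us compute the coefficient of $x_1x_2x_3$, which corresponds to the class of a point.
Writing $P_b=M_1^{-1}[P_{(-1,2)},P_{(-1,1)}]$ and applying (R3) and (R4), we obtain
$$[P_a,P_b]=M_1\bigl(P_{(-1,2)}P_{(0,1)}+\varepsilon P_{a+b}\bigr),\qquad
\varepsilon=\frac{M_1^2+M_2}{2M_1}-1=\frac{\mathbf q^2+\mathbf q+1-\mathbf e}{\mathbf q}.$$
By (R2), the coefficient of $x_1x_2x_3$ in $\bfE_T^\circ$ is $\varepsilon/M_1$.
By \eqref{eq:scalar}, its coefficient in $\Theta(\bfE_T^\circ)$ is
$$\frac{q^2+q+1-|E(k)|}{q-1},$$
which counts the skyscraper sheaves on $\bP^2\setminus E$.
Ordering the other terms of $P_aP_bP_c$, we find that the coefficient in \eqref{eq:mod} is
$$\frac{q^3}{(q-1)^3}+\frac{q\,|E(k)|+q^2\varepsilon(1)}{(q-1)^2}=\frac{q^4+q^3-q}{(q-1)^3}.$$
The curve $E$ has dropped out, as it must.
The numerator is the number of pairs of linearly dependent vectors in $k^3$, that is, of representations of dimension $(1,1,1)$ of the Beilinson quiver with relations.
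\end{example}

\end{document}
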